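# Algebraic foliations with a closed transcendental leaf

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polynomial vector field on $\mathbb C^2$ with one proper transcendental trajectory either has an algebraic integrating factor or is a rational pull-back of a Riccati equation. Nothing is assumed about the topology or growth of the trajectory. The same alternative holds for every foliation of a projective surface with algebraic limit set, with no hypothesis on singularities or holonomy. We also extend Ueda's pseudoconcavity theorem to normal crossing divisors with torsion normal bundle.

## 1. Introduction

Let $\mathcal F$ be a holomorphic foliation on a smooth complex projective surface $X$. Call $\mathcal F$ **classical** if at least one of the following holds:

1. Its pull-back by a generically finite morphism is defined by a closed rational 1-form.
2. It is the pull-back of a Riccati foliation by a dominant rational map.

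Apart from algebraic operations, such an equation is solved by one quadrature or by one linear equation of order two.

**Theorem A.** *Let $\xi=a\,\partial_x+b\,\partial_y$ be a polynomial vector field on $\mathbb C^2$. Suppose that the closure of one trajectory is a non-algebraic analytic curve. Then the foliation is classical. Explicitly, one of the following holds:*

- *the form $R^{1/N}(a\,dy-b\,dx)$ is closed for some rational function $R\ne0$ and some $N\geq1$;*
- *there are algebraically independent $P,Q\in\mathbb C(x,y)$ and $\alpha,\beta,\gamma\in\mathbb C(t)$ with*
$$\xi(Q)=\big(\alpha(P)Q^2+\beta(P)Q+\gamma(P)\big)\,\xi(P).$$

**Theorem B.** *Let $D\subset X$ be an algebraic curve. If $X\setminus D$ contains infinitely many irreducible closed analytic curves invariant by $\mathcal F$, then $\mathcal F$ is classical. In particular, $\mathcal F$ is classical if its limit set lies in an algebraic curve, or if it has a nonconstant meromorphic first integral on a Zariski open set.*

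Both results rest on a theorem about a single curve. Let $B=\bigcup B_i$ be a connected curve with simple normal crossings. We call $B$:

- *big* if it supports a divisor of positive self-intersection;
- *of fibre type* if some $A=\sum a_iB_i$, with positive integers $a_i$, satisfies $A\cdot B_i=0$ for all $i$;
- *torsion* if it is of fibre type and $\mathcal O(A)|_B$ has finite order.

**Theorem C.** *Let $L\subset X\setminus D$ be an irreducible, non-algebraic, closed analytic curve invariant by $\mathcal F$. Blow up points of $D$ until $D$ has simple normal crossings and the singularities of $\mathcal F$ on $D$ are reduced. Let $Z\subset D$ be the set where $\overline L$ is not analytic.*

*If $\mathcal F$ is not classical, then every connected component $B$ of $Z$ is of fibre type and is not torsion, and $\mathcal F$ is defined near $B$ by a closed logarithmic form with polar set $B$.*

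Theorem B disposes of this last configuration when there are infinitely many curves $L$. I do not know whether it can occur for a non-classical foliation with only finitely many. It cannot occur in $\mathbb C^2$.

**Theorem D.** *Let $B\subset X$ be torsion. Either $B$ is the support of a fibre of a morphism from $X$ to a curve, or there is a strictly plurisubharmonic function on a punctured neighbourhood of $B$ that tends to $+\infty$ at $B$.*

### Previous results

Brunella [Br1] proved that a polynomial foliation with a proper transcendental end that is *planar and isolated* is a Riccati foliation, adapted to a polynomial of type $\mathbb C$ or $\mathbb C^*$. Theorem A needs no topological hypothesis. Infinite topology is common:

- The field $2y\,\partial_x+(y^2+1)\partial_y$ has the invariant curve $y^2=e^x-1$, of infinite genus.
- The field $(2x+2y)\partial_x+(3y+3x^2)\partial_y$ has the proper trajectories $s\mapsto(s^2\wp(s+c),\,s^3\wp'(s+c)/2)$, where $\wp'^2=4\wp^3+4$. They have infinitely many ends.

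Bustinduy [Bu] studied trajectories of type $\mathbb C^*$, and stated that one proper transcendental trajectory of this type forces all trajectories to be proper. That statement needs correction. For real irrational $\lambda$, the field
$$x\,\partial_x+((\lambda+x)y+1)\,\partial_y$$
preserves the graph of the entire function $\varphi=\sum a_nx^n$, where $a_0=-1/\lambda$ and $a_n=a_{n-1}/(n-\lambda)$. Over $x\neq0$ this graph is a proper transcendental trajectory of type $\mathbb C^*$. The trajectories $y=\varphi(x)+cx^\lambda e^x$ with $c\neq0$ are not proper.

Camacho, Lins Neto and Sad [CLS] proved that a foliation of $\mathbb P^2$ with algebraic limit set is logarithmic, assuming hyperbolic holonomy and restrictions on the singularities. Camacho and Scárdua [CS] allowed certain saddle-nodes. Theorem B makes no such assumptions, and it extends the Darboux–Jouanolou theorem to transcendental curves.

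The exception in Theorem C parallels the case left open for smooth compact leaves with abelian holonomy by Claudon, Loray, Pereira and Touzet [CLPT, Theorem C].

Theorem D is due to Ueda [Ue] for smooth curves. Koike [Ko] constructed the function for reduced nodal curves whose dual graph is a tree and whose Ueda class is nonzero on every component.

### Cited tools

We use the standard theory of reduced singularities [Br2, IY, MM], the sectorial theory recalled in §5, and the following results.

- **(T1)** [An] On a connected pseudoconcave surface, the field of meromorphic functions has transcendence degree at most 2.
- **(T2)** (Totaro, Neeman; see [LPT, Theorems 2.1 and 2.3].) Three disjoint connected effective divisors with proportional Chern classes are supported on fibres of a morphism to a curve. So is a connected effective divisor $A$ with $\mathcal O(A)|_{2A}$ trivial.
- **(T3)** [LPT, Theorems C–E] A transversely projective foliation is classical if its structure is affine or has an irregular singularity.
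- **(T4)** [PM] No nonconstant orbit of a holomorphic germ converges to an irrationally indifferent fixed point.
- **(T5)** [NR, Theorem 3.4] A connected complete Kähler manifold with a continuous plurisubharmonic exhaustion and at least three ends maps properly and holomorphically onto a Riemann surface.

## 2. Proof of Theorem D

### 2.1. Semistable covers

Let $B$ be of fibre type, and let $U$ be a neighbourhood that retracts onto $B$. The bundle $\mathcal O(A)|_U$ is topologically trivial, so it has roots of all orders. Take $N$ divisible by all $a_i$ and form an $N$-cyclic cover branched along $A$. Take a component of its normalization and resolve the singularities, which are of type $A_n$, minimally.

This gives $q:\widetilde U\to U$ with $q^*A=NY$, where $Y$ is connected and reduced, with simple normal crossings [BHPV, III.10]. Off $B$, the map $q$ is an unramified cyclic cover. Let $\mathfrak G$ be its group.

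If $\mathcal O(Y)|_Y$ is torsion, then $B$ is torsion. Indeed, $\mathfrak G$ acts by a character on a trivializing section of a power, so a further power descends.

Conversely, if $B$ is torsion, replace $A$ by a multiple with $\mathcal O(A)|_B$ trivial. The exponential sequence provides an $N$-th root that is trivial on $B$. Then $\mathcal O(Y)|_Y$ is trivial, and $\mathfrak G$ acts on its trivialization by a faithful character. We call such a cover *good*.

### 2.2. The Ueda class

Take a good cover. Suppose first that $\mathcal O(Y)|_{nY}$ is trivial for every $n$, and put $d=|\mathfrak G|$. The product of the translates of a trivialization of $q^*\mathcal O(A)$ on $q^*(2dA)$ is invariant. Since $A_n$ singularities are rational, it descends to a trivialization of $\mathcal O(dA)|_{2dA}$. By (T2), $B$ supports a fibre.

Otherwise, let $n\ge1$ be maximal with $\mathcal O(Y)|_{nY}$ trivial. It suffices to construct the function on $\widetilde U\setminus Y$ and sum over $\mathfrak G$. For smooth $Y$ this is [Ue, Theorem 1], so assume that $Y$ has nodes. We follow Ueda's method, adding logarithmic terms at the nodes.

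Cover $Y$ by bidiscs $U_p$ about the nodes and by Stein neighbourhoods $U_i\cong Y_i^\circ\times\mathbb D$, which exist by Siu's theorem. Here $Y_i^\circ$ is a component with small discs about the nodes removed. Choose equations $z_\alpha$ of $Y$ with $z_\alpha/z_\beta=1+O(z^n)$. Use coordinates $(t,z_i)$ on $U_i$, and $(x,y)$ with $z_p=xy$ on $U_p$.

Put $w_\alpha=z_\alpha^{-n}$ and $\ell=-\log|z|$. The differences $w_p-w_i$ are holomorphic. Their restrictions $c_{ip}$ to $Y$ define a class $c\in H^1(Y,\mathcal O_Y)$. This class is nonzero, since otherwise correcting the $w_\alpha$ would increase $n$. There are two cases.

- **(I)** The class $c$ is nonzero on some component. Put $\varepsilon=1$.
- **(II)** The class $c$ vanishes on every component. Correct the $w_\alpha$ so that the $c_{ip}$ are constants, and put $\varepsilon=1/\ell$.

### 2.3. A harmonic splitting

For the moment treat $\ell$ as a large parameter. Let $\mathcal R$ be the ring of rational functions of $\ell$ that are bounded at infinity.

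*Any holomorphic functions $c_{ip}$ on the annuli $U_i\cap U_p\cap Y$ can be written as $h_i-h_p$, where $h_i$ is harmonic on $Y_i^\circ$ and*
$$h_p=h_p'(x)+h_p''(y)+b_p\log|x|,$$
*with $h_p',h_p''$ harmonic on discs. On the branch $x=0$, the symbol $\log|x|$ means $-\ell-\log|y|$. All these functions are finite $\mathcal R$-linear combinations of fixed functions, and $b_p=O(1/\ell)$.*

To prove this, let $b=(b_p)$ be a cycle of the dual graph, oriented by the choice of $x$ at each node. The logarithmic coefficients then sum to zero on each $Y_i$. Hodge theory therefore solves the problem on each $Y_i$ separately, uniquely up to a constant $e_i$.

It remains to match the constant terms on the two branches at each node. This is an equation between 1-cochains of the graph,
$$\ell\, b=Mb+de+\gamma,$$
where $M$ is a fixed linear map and $\gamma$ is a fixed cochain. The cochains are the direct sum of the cycles and the coboundaries. So for large $\ell$ there is a unique solution $(b,de)$. It is rational in $\ell$, with $b=O(1/\ell)$ and $de=O(1)$. This proves the assertion.

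For the Ueda cocycle we obtain more. In case (I), the limit of $\bar\partial h_i$ as $\ell\to\infty$ is nonzero on some component. In case (II), the nonconstant part of $h$ has coefficients $O(1/\ell)$. Moreover $\lim\ell b$ is the cycle part of $\gamma$, which is nonzero because $c\ne0$.

Extend each $h_i$ independently of $z_i$. We construct
$$u_\alpha=w_\alpha+\sum_{a+b\le n}z_\alpha^a\bar z_\alpha^{\,b}\,h_\alpha^{ab},\qquad u_i-u_p=O(|z|^{n+1}),$$
by induction on $a+b$, with $h^{00}$ the splitting of the Ueda cocycle. The Taylor coefficients of positive order in $(z,\bar z)$ of a pluriharmonic function are holomorphic or antiholomorphic. So the splitting and its complex conjugate remove the error at each step.

Now substitute $\ell=-\log|z_\alpha|$ in $u_\alpha$. Glue the $u_\alpha$ to a function $u$ by a partition of unity that is constant near the nodes. Since $r'=O(\ell^{-2})$ for $r\in\mathcal R$, on the overlaps we have
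$$u-u_\alpha=O(\ell^{-2}|z|^n).\tag{2.1}$$
The same bound holds after differentiation by $\partial_t$, $z\partial_z$ and their conjugates.

### 2.4. The Levi form

Evaluate forms on a tangent vector and write
$$e=|\partial u|,\qquad \sigma=|dz/z|.$$
On $U_i$ put $T=|dt|$ and $\kappa=T^2$. On $U_p$ put $T=|dx/x|$ and $\kappa=(|x|^2+|y|^2)T^2$. The formula for $u_\alpha$ gives
$$|u|\,\sigma\le C(e+\varepsilon T).\tag{2.2}$$

We discard errors that are $O(|z|^{1/2}(e^2+T^2))$. By (2.2), these include all terms $O(\ell^C\sigma(\sigma+T))$.

For $r\in\mathcal R$ we have $r'=O(\ell^{-2})$ and $r''=O(\ell^{-3})$. Hence $|\partial\bar\partial u_\alpha|\le C\ell^{-2}\sigma(\sigma+T)$. Together with (2.1) and (2.2), this gives
$$|u|\,|\partial\bar\partial u|\le C\ell^{-2}(eT+\varepsilon T^2+\kappa).$$
Since $\operatorname{Lev}|u|^2=|\partial u|^2+|\bar\partial u|^2+2\operatorname{Re}(\bar u\,\partial\bar\partial u)$, near $Y$ we get
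$$\operatorname{Lev}|u|^2\ \ge\ \tfrac12e^2+|\bar\partial u|^2-C\ell^{-2}(\varepsilon T^2+\kappa).\tag{2.3}$$

We shall find a real function $\beta=O(\ell)$ and a constant $c_0>0$ with
$$|\bar\partial u|^2+\operatorname{Lev}\beta\ \ge\ c_0\,\varepsilon\,(\kappa+T^2/\ell).\tag{2.4}$$
Then $|u|^2+\beta$ is the required function. Up to discarded errors, (2.4) may be checked along the curves $z_\alpha=\text{const}$. We use two devices.

*First device.* Let $\eta$ be a smooth real $(1,1)$-form with $\int_Y\eta>0$. Then there is $\beta=O(\ell)$ with $\eta+\operatorname{Lev}\beta\ge c_0\kappa$.

Indeed, the image of the intersection matrix of $Y$ consists of the vectors with sum zero. So adding a combination of the functions $\log\|s_{Y_i}\|$ makes the integral positive on each $Y_i$. Solving a Laplace equation on each $Y_i$ then makes the form positive there. The values of the solutions at the nodes can be matched. To see this, add a small multiple of a cut-off of $\log(|x|^2+\tau)$. This preserves positivity, and lowers the value at $x=0$ arbitrarily as $\tau\to0$.

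*Second device.* Let $\psi$ be a radial subharmonic smoothing of $\max(\log(r_1/|x|),0)$ on the punctured disc, with $r_1$ small. Put $N_p=\psi(x)\psi(y)$ on $U_p$, extended by zero. Differentiating twice along $\log|x|+\log|y|=-\ell$ gives
$$\operatorname{Lev}(N_p/\ell)=(1+O(1/\ell))\,\eta_p-\frac{\theta_p\,T^2}{2\ell}.$$
Here $\eta_p\ge0$ is a fixed form of positive mass, supported on two annuli. The function $\theta_p\in[0,1]$ is supported near $p$ and equals 1 on a smaller neighbourhood of $p$.

In case (I), $|\bar\partial u|^2\ge\eta_0$ for a fixed form $\eta_0\geq0$ of positive mass. Choose $\tau>0$ so small that $\eta_0-\tau\sum\eta_p$ has positive mass. Apply the first device to this form and add $-\tau\sum N_p/\ell$. This gives (2.4).

In case (II), choose $p$ with $\lim\ell b_p\ne0$. If $r_1$ is small, then $|\bar\partial u|^2\ge c_1\theta_pT^2/\ell^2$ for some $c_1>0$. Therefore
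$$|\bar\partial u|^2+\operatorname{Lev}(c_1N_p/\ell^2)\ \ge\ \frac{c_1\eta_p}{2\ell}.$$
Now apply the construction of case (I), divided by $\ell$. This proves (2.4) and Theorem D. ∎

## 3. From local to global integrability

In this section $\mathcal F$ has no rational first integral. Choose rational functions $x,y$ such that $\mathcal F$ is given by $\omega_0=dy-P\,dx$, and put $\delta=\partial_x+P\partial_y$.

An *integrating tensor* on an open set is a nonzero meromorphic tensor $G\omega_0^{\otimes N}$ whose local $N$-th roots are closed. Equivalently,
$$\delta G+NP_y\,G=0.\tag{3.1}$$
Products of integrating tensors are integrating tensors. If $G$ is algebraic over $\mathbb C(X)$, then $\mathcal F$ is classical.

The next lemma is a form of Painlevé's reduction theorem [Pa].

**Lemma 3.1.** *Let $\pi:X\to C$ be a morphism to a curve with connected fibres. If $\mathcal F$ has an integrating tensor on $\pi^{-1}(\Delta)$ for some disc $\Delta$, then $\mathcal F$ is classical.*

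*Proof.* Put $K=\mathbb C(C)$ and $E=\mathbb C(X)$, and choose $x\in K$. Let $\mathbb K$ be a universal differential extension of $K$ containing the meromorphic functions on $\Delta$. The group $\operatorname{Aut}_\delta(\mathbb K/K)$ has fixed field $K$. Let $E_{\mathbb K}$ be the function field of the generic fibre over $\mathbb K$. After shrinking $\Delta$, we have $G\in E_{\mathbb K}$. Let $M$ be the field of $\delta$-constants of $E_{\mathbb K}$.

Suppose that $M\subset\mathbb K$. By (3.1), $G^\sigma/G\in\mathbb K$ for every $\sigma\in\operatorname{Aut}_\delta(\mathbb K/K)$. Hence $G_y/G\in E$. Also $\delta G/G\in E$, so $dG/G$ is rational. Thus $\mathcal F$ is transversely affine, and (T3) applies.

Suppose that $M\not\subset\mathbb K$. The fields $M$ and $\mathbb K$ are linearly disjoint over the constants of $\mathbb K$. So $\mathbb KM$ is the function field of a curve defined over those constants, and $\delta$ preserves all its local rings.

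The subfield $\mathbb KM$ is stable under $\operatorname{Aut}_\delta(\mathbb K/K)$. Hence the equivalence relation that it defines on the generic fibre is defined over $K$, and so is the quotient curve. Its function field $E_0=E\cap\mathbb KM$ is stable under $\delta$, and $\delta$ preserves its local rings.

Therefore $\mathcal F$ is the pull-back of a foliation transverse to the general fibre of a surface over $C$. By [Br2, Chapter 4], according to the genus of the fibre, that foliation is Riccati, is turbulent, or has a rational first integral. A turbulent foliation is given by a closed rational form after a finite base change. ∎

**Proposition 3.2.** *Let $B$ be big or torsion.*

(a) *Unless $B$ supports a fibre, every meromorphic function near $B$ is algebraic over $\mathbb C(X)$.*

(b) *If $\mathcal F$ has an integrating tensor near $B$, then $\mathcal F$ is classical.*

*Proof.* If $B$ is big, it is the support of an effective divisor with positive degree on each component. For its section $s$ and a suitable metric, $-\log\|s\|$ is strictly plurisubharmonic near $B$. By this fact or by Theorem D, $B$ has arbitrarily small pseudoconcave neighbourhoods unless it supports a fibre. So (T1) gives (a). Part (b) follows from (a) and Lemma 3.1. ∎

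## 4. The accumulation set of a closed leaf

Fix $L$ and $Z$ as in Theorem C. Since $L$ is not algebraic, $\mathcal F$ has no rational first integral, and $Z\neq\emptyset$ by Chow's theorem.

By the Thullen–Remmert–Stein theorem, $Z$ is a union of components of $D$, and $L$ extends to a closed analytic curve in $X\setminus Z$. The curve $Z$ is invariant, because $\overline L$ is invariant and has empty interior.

*No connected component of $Z$ is negative definite.* Otherwise we could contract it by Grauert's theorem and extend $L$ across the resulting point.

On a small transversal at a general point of a component $Z_i$, the curve $L$ cuts out a set $S_i$. This set is closed and discrete in the punctured disc, and it accumulates at 0. Holonomy preserves its germ. Put
$$N_i(T)=\#\{s\in S_i:\ |s|\ge e^{-T}\}.$$
Changing the transversal changes $N_i$ and $T$ only by bounded amounts.

### 4.1. Blocks

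At a nondegenerate singular point, write the foliation as $x\partial_x-\lambda y(1+\cdots)\partial_y$. The index 1 will refer to $\{x=0\}$ and the index 2 to $\{y=0\}$.

**Lemma 4.1.** *Suppose that a separatrix $\{y=0\}$ lies in $Z$ and is not the strong separatrix of a saddle-node. Then the other separatrix $\{x=0\}$ lies in $Z$. At a nondegenerate point, $\lambda\notin\mathbb R_{<0}$ and*
$$N_2(T)\le CN_1(CT)+C.$$
*At a saddle-node, for large $T$,*
$$N_2(T)\le CN_1(C\log T)+C.$$

*Proof.* If $\lambda<0$, the point is linearizable and $\lambda$ is irrational. Nearby leaves other than the axes have three-dimensional closures, which is impossible for $L$.

If $\lambda\notin\mathbb R$, the point is also linearizable. The leaves off the axes are the fibres of the map $\lambda\log x+\log y$ to the compact curve $\mathbb C/2\pi i(\mathbb Z+\lambda\mathbb Z)$. Locally $L$ is a finite union of them. So $L$ accumulates on both axes, and $N_1\asymp N_2\asymp T$.

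In the remaining cases the equation is $dy/y=f(x,y)\,dx/x^{k+1}$ with $f(0,0)\ne0$, where $k=0$ for a saddle. Put $w=\int f(x,0)\,dx/x^{k+1}$, so that
$$dy/y=(1+O(y))\,dw.$$
For large $w_0>0$, the variable $x$ is a small holomorphic function of $w$ on $|\arg(w-w_0)|<\pi/4$. There $-\log|x|$ is comparable to $|w|$ for a saddle, and to $\log|w|$ for a saddle-node.

Start at $(x(w),\epsilon)$ and lift the segment from $w$ to $w_0$ to the leaf. Since $|y|$ decreases exponentially, the final value is
$$y=\epsilon\exp(w_0-w+O(\epsilon)).$$
By Rouché's theorem, every small $y\neq0$ is obtained from some $w$ with $|\operatorname{Im}w|<4$ and $\operatorname{Re}w=-\log|y|+O(1)$. On this half-strip, $w\mapsto x$ has bounded multiplicity. The assertions follow. ∎

Group the components of $Z$ into *blocks* by joining those that meet at nondegenerate singular points.

**Lemma 4.2.** *Every connected component of $Z$ has a block that contains no weak separatrix of a saddle-node.*

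*Proof.* Otherwise, passing repeatedly from weak to strong separatrices produces a cycle of blocks. By Lemma 4.1, the counting function of some strong separatrix then satisfies $N(T)\le CN(C\log T)+C$. In particular $N(T)\le CN(T/2)+C$ for large $T$, so $N$ grows polynomially.

But the holonomy of a strong separatrix is nontrivial and tangent to the identity. One of its orbits already gives $N(T)\ge ce^{T}$, a contradiction. ∎

Fix such a block $B=\bigcup B_i$. Its nodes are nondegenerate. Every other singular point of $\mathcal F$ on $B$ is a saddle-node with strong separatrix in $B$, and so has index 0 along $B$. The Camacho–Sad formula gives
$$B_i^2=-\sum_{\text{nodes }p\in B_i}\lambda_{i,p},\tag{4.1}$$
where at each node $\lambda_{2,p}=\lambda$ and $\lambda_{1,p}=1/\lambda$.

### 4.2. Three types

Let $S$ be closed and discrete in a punctured disc, and suppose that it accumulates at 0. Let $G(S)$ be the group of germs of biholomorphisms that preserve the germ of $S$. This is a one-leaf version of the virtual holonomy of [CLS]. Let $G_1(S)$ be the subgroup of germs tangent to the identity. The next proof uses the conjugation argument of Nakai [Na].

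**Lemma 4.3.**

(a) *If $G_1(S)\ne1$, all its nontrivial elements have the form $t+a\,t^{k+1}+\cdots$ with the same $k$ and with $a\neq0$. The coefficient $a$ identifies $G_1(S)$ with a discrete subgroup of $\mathbb C$. All multipliers in $G(S)$ are roots of unity.*

(b) *If $G_1(S)=1$, then $G(S)$ is abelian. If it also has a multiplier of modulus $\neq1$, it is conjugate to a discrete subgroup of $\mathbb C^*$.*

*Proof.* (a) Take $f\in G_1(S)\setminus\{1\}$ with $k$ minimal. For $g\in G_1(S)$, let $a(g)$ be the coefficient of $t^{k+1}$. After replacing $f$ by $f^{-1}$ if necessary, $S$ meets a small attracting petal. Choose a coordinate $w$ there with $f(w)=w+1$. The set
$$S_\infty=\{w\in\mathbb C:\ w+n\in S\text{ for all large }n\}$$
is nonempty, closed and discrete. For $s\in S_\infty$ and large $n$, the points $g(s+n)-n$ lie in $S_\infty$ and tend to $s+a(g)/a(f)$. So they eventually equal this limit.

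Hence the image of $a$ is discrete. If $a(g)=0$, then $g$ has fixed points accumulating at 0, so $g=1$. Conjugation by a germ with multiplier $\mu$ multiplies $a$ by $\mu^{\pm k}$. Thus $\mu^k$ preserves a nonzero discrete group and is a root of unity.

(b) Commutators lie in $G_1(S)$. In the Koenigs coordinate of a hyperbolic element, all commuting germs are linear. The group is discrete because $S$ is. ∎

Write $S^{1/m}=\{t:t^m\in S\}$. Every element of $G(S)$ lifts to $G(S^{1/m})$. We call $S$:

- *parabolic* if $G_1(S^{1/m})\ne1$ for some $m$, and then its *order* is $k/m$, which does not depend on $m$;
- *hyperbolic* if some $G(S^{1/m})$ has a multiplier of modulus $\ne1$;
- *elliptic* otherwise.

These cases exclude each other by Lemma 4.3. In the hyperbolic case the hyperbolic element commutes with the rotations of order $m$, so it descends to $G(S)$.

**Lemma 4.4.** *All the sets $S_i$ of the block $B$ have the same type. In the parabolic case, $B$ is of fibre type. In the other cases, $B$ contains no saddle-node and is a connected component of $Z$.*

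*Proof.* Consider a node. If $\lambda\notin\mathbb R$, both sets are hyperbolic. If $\lambda$ is real and irrational, both are elliptic by Lemma 4.3.

Let $\lambda=a/b$ in lowest terms. If the point is linearizable, then locally $L=\{x^ay^b\in S'\}$ for some set $S'$. So $S_1=S'^{1/a}$ and $S_2=S'^{1/b}$. If it is not linearizable, the two holonomies have nontrivial iterates tangent to the identity, of orders $ka$ and $kb$ [MR2].

In both cases the types agree, and in the parabolic case the ratio of the orders is $\lambda$. By (4.1), the orders then form a positive rational null vector of the intersection matrix.

Finally, the holonomy of a strong separatrix forces the parabolic type. ∎

Suppose that $B$ is of fibre type and that $\lambda=a_1/a_2$ at every node. Then on a semistable cover every node of $Y$ is a $1:1$ saddle. The other singular points on $Y$ are saddle-nodes lying over those of $B$.

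We will use the following remark three times.

> **(∗)** Suppose that there are no saddle-nodes and that all nodes are linearizable. Then $\mathcal F$ has local first integrals that are reduced equations of $Y$. These define a finitely generated holonomy group of $Y$, contained in $G(S)$, where $S$ is now taken on the cover. There is no sequence of finite orbits in $S$ tending to 0, since such orbits would give compact curves in $L$. In particular, the holonomy group is infinite.

**Proposition 4.5.** *The block $B$ is not elliptic.*

*Proof.* Suppose that it is. Then every $\lambda$ is positive, and (4.1) gives
$$\Big(\sum a_iB_i\Big)^2=-\sum_{\text{nodes}}\frac{(a_1-\lambda a_2)^2}{\lambda}.$$
Since $B$ is a connected component of $Z$, this form is not negative definite. Its kernel is therefore a line spanned by a positive vector, which we may take to be integral. So $B$ is of fibre type and every $\lambda=a_1/a_2$ is rational. The local holonomies have finite order, so the nodes are linearizable [MM], and (∗) applies.

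The holonomy group is abelian. Each generator $g$ has finite order or is irrationally indifferent. Fix a small closed disc. By (T4), an orbit in $S$ that stays in the disc for all positive times, or for all negative times, is periodic.

Only finitely many points of $S$ leave the disc under iteration of $g^{\pm1}$. Indeed, their last positions in the disc lie in a finite set, and none of those positions has an infinite past orbit in the disc.

Hence the $g$-orbit of $s\in S$ is finite for small $s$, and tends to 0 with $s$. Since the generators commute, the same holds for orbits of the whole group. This contradicts (∗). ∎

**Proposition 4.6.** *Suppose that $B$ is hyperbolic and $\mathcal F$ is not classical. Then $B$ is of fibre type and is not torsion. Near $B$, the foliation is given by a closed logarithmic form $\omega_B$ with residue divisor $A$ and with no zeros off $B$.*

*Proof.* On each transversal take the form $\omega=dt/t$, where $t$ is the Koenigs coordinate. Then $L$ is given by $\int\omega\in\Xi$, where $\Xi\subset\mathbb C$ is discrete and its group of translations is a lattice.

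Every node is linearizable. In suitable coordinates, the same description of $L$ holds there with $\omega=\lambda\,dx/x+dy/y$. For $\lambda\notin\mathbb R$ this was seen in Lemma 4.1. For $\lambda=a/b$, take $x^ay^b$ to be a Koenigs coordinate of $S'$.

So the form and the lattice can be continued together along $B$. After a loop, $\omega$ is multiplied by a constant that preserves a lattice, hence by a twelfth root of unity. Thus $\omega^{\otimes12}$ is an integrating tensor near $B$. By Proposition 3.2, $B$ is neither big nor torsion.

Let $r_i=|\operatorname{Res}_{B_i}\omega|$. By (4.1),
$$\Big(\sum_j r_jB_j\Big)\cdot B_i=r_i\sum_p\big(|\lambda_{i,p}|-\operatorname{Re}\lambda_{i,p}\big)\ge0 .$$
Since $B$ is not big, all $\lambda$ are positive. As in Proposition 4.5, $B$ is then of fibre type. Normalizing the residues to be the $a_i$ makes $\omega$ single-valued. ∎

## 5. Parabolic blocks

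**Proposition 5.1.** *If $B$ is parabolic, then $\mathcal F$ is classical.*

Take a semistable cover with $N$ sufficiently divisible. Then $G_1(S)\ne1$ on some component of $Y$. The same holds on all components: linearizable nodes identify the two sets $S$, and the other nodes have nontrivial holonomy tangent to the identity.

### 5.1. Sectorial first integrals

We recall two local results.

**Écalle–Voronin** (see [IY, §21]). Let $h=t+at^{k+1}+\cdots$ with $a\ne0$. There are sectors $V_j$, $j\in\mathbb Z$, on the Riemann surface of $\log t$, with bisectors $\pi/k$ apart and with any opening less than $2\pi/k$. On them there are holomorphic functions $F_j\sim\text{const}\cdot t^{-k}$ such that
$$F_j\circ h=F_j+c,\qquad F_{j+1}=\varphi_j(F_j).$$
Each $\varphi_j-\mathrm{id}$ is $c$-periodic and tends to 0 in a half-plane.

We call $(F_j)$ a *Fatou system*. It is unique up to replacement by $(\alpha F_{j+s}+\beta)$. A germ tangent to the identity that commutes with $h$ acts on all $F_j$ by one translation. If all $\varphi_j=\mathrm{id}$, then $dF_j$ is a meromorphic form.

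**Martinet–Ramis** [MR1, MR2]. Let $p$ be a non-linearizable $1:1$ saddle, with $z=xy$, or a saddle-node with strong separatrix $z=x=0$. On the part of a bidisc where $z\in V_j$ there is a holomorphic first integral $H^p_j$, equal to $y\,z^\mu\exp(z^{-k})$ in sectorial normalizing coordinates. These first integrals have the following properties.

- On transversals to $\{z=0\}$, the functions $\log H_j^p$ restrict to Fatou systems of the holonomy, all with the same $\varphi_j$.
- If all $\varphi_j=\mathrm{id}$, the normalization converges.
- At a saddle, $H_j^p$ has no zeros.
- At a saddle-node, $H^p_j$ vanishes simply along a graph over $V_j$. On the overlaps where $\exp(z^{-k})\to\infty$, we have $H^p_{j+1}=H^p_j+b_j$ for a constant $b_j$.

On each transversal to $Y$, take a Fatou system of a nontrivial element of $G_1(S)$. If some $\varphi_j\neq\mathrm{id}$, its first nonzero Fourier term shows that the translations commuting with it form a cyclic group. Then $G_1(S)$ is cyclic, and the choice of the element does not matter. If all $\varphi_j=\mathrm{id}$, then $dF_j$ does not depend on this choice, up to a constant factor.

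We can therefore continue a Fatou system along all of $Y$. We use holonomy on the regular part, the first integral $xy$ at linearizable nodes, and the $H_j^p$ at the other singular points. The maps $\varphi_j$ do not change under continuation. After a loop, the system becomes $(\alpha F_{j+s}+\beta)$.

**Lemma 5.2.** *We always have $\alpha^{12}=1$, and $B$ is torsion.*

*Proof.* Suppose that some $\varphi_j\ne\mathrm{id}$. The translations commuting with all $\varphi_j$ form an infinite cyclic group $\Lambda$. We have $\alpha\Lambda=\Lambda$, so $\alpha=\pm1$.

Otherwise, $\omega=dF_j$ is meromorphic. On each transversal, let $\Gamma$ be the set of times $c$ for which the flow dual to $\omega$ preserves $S$. By Lemma 4.3, this is a nonzero discrete subgroup of $\mathbb C$.

The group $\Gamma$ is the same on both sides of a node. To see this, choose vector fields $v_1,v_2$ parallel to the two transversals, with $\omega(v_i)=1$. They are holomorphic and vanish on $Y$. Their time-$c$ maps are thus defined near $Y$ and preserve $\mathcal F$. They send each point into the same leaf, because $v_1-v_2$ is tangent to $\mathcal F$. Leaves near $Y$ pass from one transversal to the other, as in Lemma 4.1. So one map preserves $S_1$ exactly when the other preserves $S_2$. Hence $\alpha\Gamma=\Gamma$ and $\alpha^{12}=1$.

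In both cases, the leading terms of the $F_j$ define a nowhere vanishing section of $\mathcal O(kY)|_Y$, up to the factors $\alpha$. So $\mathcal O(Y)|_Y$ is torsion, and $B$ is torsion by §2.1. ∎

From now on take the cover to be good. If all $\varphi_j=\mathrm{id}$, the product of the $\mathfrak G$-translates of $\omega^{\otimes12}$ is an integrating tensor near $B$. Proposition 3.2 then finishes the proof.

Assume therefore that some $\varphi_j\neq\mathrm{id}$, and normalize $\Lambda=2\pi i\mathbb Z$. Glue local equations of $Y$ that agree to first order into a smooth $\mathfrak G$-equivariant function $z$. The sectors become global connected open sets
$$V_j=\{0<|z|<r,\ \ |\arg z-\theta_0-j\pi/k|<3\pi/4k\}\subset\widetilde U\setminus Y .$$
There are $2k$ sectors and $2k$ connected overlaps, and $\mathfrak G$ permutes each family freely.

Along a loop in $V_j$ we have $s=0$ and $\alpha=1$, so $\beta\in\Lambda$. Hence
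$$H_j=e^{F_j}$$
is a single-valued meromorphic first integral on $V_j$. It satisfies $H_{j+1}=\psi_j(H_j)$, where $\psi_j$ is a germ of biholomorphism at 0 or at $\infty$, alternately. Deck transformations, and the shift by $2k$, carry $H_j$ to a constant times some $H_{j'}^{\pm1}$.

Suppose that $B$ supports a fibre of $\pi:X\to C$. Then $V_0$ contains a component of $q^{-1}\pi^{-1}(\Delta)$ for a small disc $\Delta$. The product of $dH_0$ over its sheets is an integrating tensor on $\pi^{-1}(\Delta)$, and Lemma 3.1 applies. So we may assume that $B$ does not support a fibre.

### 5.2. The transition maps are Möbius transformations

**Lemma 5.3.** *Every $\psi_j$ is a Möbius transformation.*

*Proof when $Y$ contains a saddle-node.* At each saddle-node $p$ we have $H_j=c_p(H_j^p)^{m_p}$, where the integer $m_p\ne0$ does not depend on $j$. These points account for all zeros and poles of $H_j$. Counting zeros and poles on a compact real surface $\{z=\text{const}\}$ gives $\sum m_p=0$. So both signs occur.

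Consider an overlap where $H^p_{j+1}=H^p_j+b_j$. If $|m_p|=1$, then $\psi_j$ is Möbius. If $|m_p|>1$, then $(H+b_j)^{m_p}$ must be a function of $H^{m_p}$, so $b_j=0$. A point with $m_p>0$ thus handles all the germs at $\infty$, and a point with $m_p<0$ handles all the germs at 0.

*Proof when $Y$ contains no saddle-node.* We construct global first integrals by a $\bar\partial$ version of Darboux's argument.

*Step 1: closed level sets.* Now $H_j$ has no zeros or poles. We may assume that $H_0\to0$ on the overlap of $V_0$ and $V_1$. On the other overlaps of these two sectors, $H_0$ and $H_1$ tend to $\infty$.

For small $\epsilon$, the functions $H_0$ and $\psi_0^{-1}(H_1)$ glue to a function $H$ on a set $W=\{|H|<\epsilon\}\subset V_0\cup V_1$. The set $W$ stays away from the lateral boundary of $V_0\cup V_1$ and from $|z|=r$. So the preimage under $H$ of a compact subset of the punctured $\epsilon$-disc is closed in $\widetilde U\setminus Y$.

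*Step 2: global first integrals.* For $0<|c|<\epsilon$, let $\chi_c$ be a cut-off function supported near $c$ and equal to 1 near $c$. Extend $\chi_c(H)/(H-c)$ by zero, and sum over the sheets of $q$. This gives a function $u_c$ on $X\setminus B$ that is constant on leaves.

Away from its poles, $\bar\partial u_c$ agrees with a smooth closed $(0,1)$-form on $X\setminus B$. Since $F_j=O(|z|^{-k})$, Cauchy's estimates bound this form by a power of the inverse distance to $B$. The exponent does not depend on $c$.

Let $D'$ be the union of $B$ and a general very ample curve, so that $X\setminus D'$ is affine. By Hörmander's theorem, the form equals $\bar\partial w_c$ on $X\setminus D'$, where $w_c$ is square integrable against a fixed power of the distance to $D'$. The function $f_c=u_c-w_c$ is meromorphic on $X\setminus D'$.

Let $v\neq0$ be a regular algebraic vector field on $X\setminus D'$ tangent to $\mathcal F$. Then $v(f_c)=-v(w_c)$ is holomorphic. The mean value formula and an integration by parts show that it has polynomial growth, of order independent of $c$. So all the $v(f_c)$ lie in one finite-dimensional space.

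Consequently there is an integer $m$ such that, for any distinct $c_1,\dots,c_m$, some nontrivial combination
$$f=\sum\lambda_\nu f_{c_\nu}$$
is a first integral of $\mathcal F$ on $X\setminus D'$.

*Step 3: $f$ is a rational function of each $H_j$.* Some transversal carries a nontrivial holonomy map $h$ tangent to the identity. It comes from a non-linearizable node, or else from (∗) and Lemma 4.3. On this transversal $f\circ h=f$.

On $V_j$, subtract from $f$ the rational function of $H_j$ with the same principal parts. On the transversal, the difference is an entire periodic function of $F_j$, with polynomial growth along a period strip. So it is constant.

*Step 4: degrees.* By Lüroth's theorem, the field generated by all these first integrals is $\mathbb C(f_0)$ for some $f_0$. Write $f_0=R_j(H_j)$ on $V_j$.

Choose the $c_\nu$ so that the numbers $R_0(c_\nu)$ are distinct regular values of every $R_j$. Take the corresponding $f$, and an index $\nu$ with $\lambda_\nu\ne0$. As a rational function of $f_0$, the function $f$ has a pole at $R_0(c_\nu)$. On $V_j$ it therefore has a pole at each of the $\deg R_j$ points of $R_j^{-1}(R_0(c_\nu))$.

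Each such pole comes from a $\mathfrak G$-translate of $\{H=c_\nu\}$. There is at most one translate for each of the two overlaps of $V_j$. Hence $\deg R_j\le2$.

If all degrees are 1, then $\psi_j=R_{j+1}^{-1}\circ R_j$ is Möbius. Otherwise two consecutive overlaps lie in one $\mathfrak G$-orbit, so a deck transformation rotates the sectors by one step. Invariance of $f_0$ then gives
$$R_j\big(b_j'/\psi_j(H)\big)=R_j(H)$$
for some constants $b_j'\neq0$. A local symmetry of a rational map of degree at most 2 is Möbius, so each $\psi_j$ is Möbius. ∎

### 5.3. End of the proof of Proposition 5.1

Use the notation of §3. By Lemma 5.3, the Schwarzian derivatives $\{H_j,y\}$ agree on overlaps and are invariant under $\mathfrak G$. They define a meromorphic function $g$ on $U\setminus B$.

On a transversal to $Y$, the Schwarzian $\{H_j,t\}$ has a pole of order exactly $2k+2$. So $g$ extends meromorphically across the general points of $B$, and hence across all of $B$. From $\delta H_j=0$ we get
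$$\delta g+2P_y\,g+P_{yyy}=0 .$$

By Proposition 3.2(a), $g$ is algebraic over $\mathbb C(X)$. If $g$ is not rational, the difference of two of its conjugates is a nonzero algebraic solution of (3.1) with $N=2$. Then $\mathcal F$ is classical.

If $g$ is rational, it defines a transversely projective structure for $\mathcal F$ on $X$. This structure is irregular because $2k+2>2$. Then (T3) shows that $\mathcal F$ is classical. ∎

### 5.4. Proofs of Theorems C and A

Suppose that $\mathcal F$ is not classical. In any connected component of $Z$, choose a block by Lemma 4.2. By Propositions 4.5 and 5.1 it is hyperbolic. By Lemma 4.4 it is the whole component. Proposition 4.6 now gives Theorem C. ∎

In Theorem A, after blowing up, $D$ is a tree of rational curves. On a connected subtree, a line bundle of degree zero on every component is trivial. So every curve of fibre type in $D$ is torsion, and $\mathcal F$ is classical by Theorem C.

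It remains to obtain the explicit forms. The ratio of two conjugates of an algebraic integrating factor is an algebraic first integral, and hence is constant. So a power of the factor is rational. In the Riccati case, the base curve is dominated by $\mathbb P^2$ and is therefore rational. ∎

## 6. Proof of Theorem B

Suppose that $\mathcal F$ is not classical. By Jouanolou's theorem [Gh], only finitely many invariant curves are algebraic. So there are infinitely many non-algebraic curves $L_\nu$ with the same set $Z$. Each connected component $B$ of $Z$ is as in Proposition 4.6.

By (∗), the holonomy group on a semistable cover is an infinite discrete subgroup of $\mathbb C^*$. Thus $\omega_B$ does not depend on $\nu$, and its periods form a lattice. Integration gives a submersion
$$\phi_B:U_B\setminus B\to E_B$$
onto an elliptic curve. The curve $E_B$ is the quotient of a punctured transversal by holonomy and deck transformations. Hence every meromorphic first integral on $U_B\setminus B$ is a meromorphic function of $\phi_B$. Likewise, near $B$, each $L_\nu$ is the preimage of a finite subset of $E_B$.

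### 6.1. A first integral

We adapt the argument of Jouanolou and Ghys [Gh]. Consider finite complex combinations $\sum\lambda_\nu L_\nu$ whose induced divisor on each $E_B$ has degree zero. They form an infinite-dimensional space.

Locally, each such combination is the residue divisor of a closed logarithmic form. On $U_B\setminus B$ we take the pull-back of a form on $E_B$. The differences of these local forms define a class in the finite-dimensional space $H^1(X,\Omega^1_{\rm closed})$.

On an infinite-dimensional subspace this class vanishes. There we get closed forms $\theta$ on $X\setminus Z$ with the given residues, which differ from the local forms by forms holomorphic also along $Z$.

The wedge product of $\theta$ with the twisted 1-form defining $\mathcal F$ lies in the finite-dimensional space $H^0(X,K_X\otimes N_{\mathcal F})$. So there are two such forms that define $\mathcal F$ and have non-proportional residues. Their ratio is a nonconstant meromorphic first integral $f$ on $X\setminus Z$. Near each $B$, it factors through a finite map $E_B\to\mathbb P^1$.

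Let $R\to\mathbb P^1$ be a Galois cover that dominates all the $E_B$. Let $M$ be an equivariant desingularization of a component of $(X\setminus Z)\times_{\mathbb P^1}R$. It is proper and generically Galois over $X\setminus Z$, and it has a holomorphic map $f':M\to R$.

On an end $e$ of $M$ lying over $B$, the map $\phi_B$ is the composition of $f'$ with a morphism $R\to E_B$. So on $e$ we have
$$\omega_B=f'^*\beta_e$$
for a holomorphic 1-form $\beta_e$ on $R$.

### 6.2. At most two ends

Suppose that $M$ has at most two ends. Then all ends have the same stabilizer in the Galois group, and this stabilizer fixes $f'^*\beta_e$.

On any end, lying over a component $B'$, the ratio $f'^*\beta_e/\omega_{B'}$ therefore descends to a holomorphic first integral on $U_{B'}\setminus B'$. It is a holomorphic function on $E_{B'}$, so it is constant.

Hence the symmetric functions of the conjugates of $f'^*\beta_e/\omega_0$ are meromorphic on all of $X$. So $\mathcal F$ has an algebraic integrating factor, a contradiction.

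### 6.3. At least three ends

We verify the hypotheses of (T5).

*The metric.* Let $\kappa_X$ and $\kappa_R$ be Kähler forms on $X$ and $R$. The projective morphism $M\to(X\setminus Z)\times R$ is an immersion outside a compact set, because each $\phi_B$ is a submersion. So $M$ has a Kähler form $\kappa$ equal to $\kappa_X+f'^*\kappa_R$ outside a compact set.

The forms $\omega_B$ are bounded for $\kappa$. Let $\rho$ be an exhaustion of $M$ equal to $-\log\|s_A\|$ on the ends. It has bounded gradient, so $\kappa$ is complete.

Locally, the fibres of $\phi_B$ consist of curves $x^ay^b=\text{const}$ of bounded area. So the sets $\{T\le\rho\le T+1\}$ have bounded volume, and $M_T=\{\rho\le T\}$ has volume $O(T)$. In particular $M$ is parabolic: a harmonic function on $M$ that is bounded above is constant.

*A harmonic function.* Fix an end $e$ over a given component $B$. On every end, the bounded closed 3-form $\operatorname{Im}\omega_B\wedge\kappa$ of the corresponding component has nonzero flux, namely a nonzero multiple of $\int_A\kappa_X$. Balancing the fluxes of two ends gives a bounded closed 3-form $\tau$ on $M$ with flux 1 through $e$.

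Fix a large connected set $K=M_{T_0}$. For regular values $T>T_0$ of $\rho$, let $v_T$ be harmonic on $M_T$, equal to one constant on $e\cap\partial M_T$ and to a smaller constant on the rest of the boundary. Let $d_T$ be the difference of these constants. Normalize so that $\min_Kv_T=0$ and $\max_Kv_T=1$.

By the maximum principle, $v_T\ge0$ on $K\cup e$, and $v_T\le1$ on $K$ and on the other ends. By Harnack's inequality, a subsequence converges locally uniformly to a nonconstant harmonic function $v$. Along this subsequence the flux of $v_T$ through $e$ is bounded. So the energy $\mathcal E_T=\int_{M_T}|dv_T|^2$ satisfies
$$\mathcal E_T\le C\,d_T=C\int_{M_T}dv_T\wedge\tau\le C\,(T\mathcal E_T)^{1/2}.$$
Thus $\mathcal E_T=O(T)$.

*It is pluriharmonic.* We use the cut-off argument of Gromov and Li (see [NR]). Since $v_T$ is harmonic, $(dd^cv_T)^2$ is a negative multiple of $|dd^cv_T|^2\kappa^2$. Choose $\chi$ equal to 1 on $M_{T/2}$ and to 0 on $\partial M_T$, with $|d\chi|\le C/T$. Stokes' formula and the Cauchy–Schwarz inequality give
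$$\int\chi^2|dd^cv_T|^2\le C\int|d\chi|^2|dv_T|^2=O(1/T).$$
So $v$ is pluriharmonic.

*The exhaustion.* The function $v$ is bounded above off $e$. By parabolicity it is unbounded on $e$. Summing $v$ over the sheets of $e$ gives an unbounded pluriharmonic function $V_B\ge0$ on $U_B\setminus B$.

The function $-V_B$ extends plurisubharmonically across $B$. The current $dd^c(-V_B)$ is a nonzero effective real divisor supported on $B$, of degree zero on every component. It is therefore a positive multiple of $A$, and $V_B\to+\infty$ at $B$.

Doing this for every $B$, and taking the maximum with a large constant, gives a continuous plurisubharmonic exhaustion of $X\setminus Z$. Its pull-back exhausts $M$.

*Conclusion.* By (T5), $M$ maps properly onto a Riemann surface. So $X$ contains uncountably many irreducible compact curves disjoint from $B$. Only countably many curves have negative self-intersection. By the Hodge index theorem, the others are numerically proportional to $A$, and hence pairwise disjoint. By (T2), $B$ supports a fibre. Then $B$ is torsion, a contradiction. This proves Theorem B. ∎
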